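\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{Claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{invariant}{Invariant}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\APX}{\mathsf{APX}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\case}[1]{\medskip\noindent\textbf{\boldmath #1}}

\title{A Better-than-7/5 Approximation for Graphic TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In Graphic TSP we are given a connected undirected graph, and we look for a shortest closed walk that visits all the nodes. To the best of our knowledge, the $7/5$ approximation of Seb\H{o} and Vygen from 2012 is the best one known for this problem.

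We present a deterministic $(57/41+\eps)$-approximation, where $57/41<1.391$. Our starting point is the local search that Bosch-Calvo, Grandoni and Jabal Ameli introduced for triangle-free 2-matching. We show that short augmentations suffice to find a large 2-matching without triangles, squares, and pentagons whose removal disconnects the graph. We then turn this 2-matching into a short tour.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a connected undirected graph. A \emph{tour} of $G$ is a multiset of edges that forms a connected spanning multigraph in which all degrees are even. Equivalently, it is a closed walk through all the nodes. Graphic TSP asks for a tour with the fewest edges. This is the metric Traveling Salesperson Problem in the shortest-path metric of an unweighted graph.

The $3/2$ approximation of Christofides and Serdyukov \cite{C76,S78} was first improved for Graphic TSP by Oveis Gharan, Saberi and Singh \cite{OSS11}. M\"omke and Svensson \cite{MS16} obtained the factor $1.461$, Mucha \cite{M14} refined their analysis to $13/9$, and in 2012 Seb\H{o} and Vygen \cite{SV14} reached $7/5$. As far as we know this factor has not been improved since; see the book \cite{TV24} for an account. In this paper we improve it.

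\begin{theorem}\label{thr:main}
For every constant $\eps>0$, there is a deterministic polynomial-time $(\frac{57}{41}+\eps)$-approximation algorithm for Graphic TSP. In particular, there is a $1.391$-approximation algorithm.
\end{theorem}

In the path version of the problem the walk must start and end at two given nodes. Traub, Vygen and Zenklusen \cite{TVZ22} proved that an $\alpha$-approximation for Graphic TSP gives an $(\alpha+\eps)$-approximation for its path version, for every constant $\eps>0$. Hence we also improve on their factor $7/5+\eps$.

\begin{corollary}
There is a polynomial-time $1.391$-approximation algorithm for Graphic Path TSP.
\end{corollary}

Unlike \cite{SV14}, we compare our solution with an optimal tour and not with the subtour LP, so we obtain no new bound on the integrality gap. Section~\ref{sec:overview} describes the algorithm and the plan of its analysis.

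\subsection{Related Work}

For general metrics, Karlin, Klein and Oveis Gharan \cite{KKO21} obtained a factor slightly below $3/2$. Factors below $7/5$ are known for special classes of graphs. In a 2-connected $n$-node graph one can find a tour with at most $4n/3$ edges if the graph is subcubic or if a Hamiltonian path is given \cite{MS16}; see \cite{INR14} for other conditions of this kind. For cubic graphs there is a long line of work, much of it based on cycle covers with few short cycles \cite{BSSS14,CLS15,DKM17,WYY23}.

A maximum triangle-free 2-matching can be computed in polynomial time by a difficult algorithm of Hartvigsen \cite{H24}. Bosch-Calvo, Grandoni and Jabal Ameli \cite{BGJ23} showed that plain local search is a PTAS: a solution which is far from optimal has many disjoint augmenting trails, hence a short one. Their analysis was simplified in \cite{KN25} and extended to edge weights in \cite{BGKN26}. Recently Noguchi and Terao \cite{NT26} proved that local search is also a PTAS when both triangles and squares are excluded, with applications to 2-connectivity problems. Excluding all cycles of length at most $5$ is NP-hard, by a result of Papadimitriou (see \cite{CP80}).

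\section{Preliminaries and Notation}

Graphs are simple unless we say otherwise, and 2-connected means 2-node-connected with at least three nodes. The optimal value of Graphic TSP is the sum of the optimal values of the blocks of $G$, and small blocks can be solved by enumeration. So we assume that $G$ is 2-connected and has $n\geq 11$ nodes. We fix an optimal tour $\OPT$ and write $|\OPT|=n+k$. Notice that $k\geq 0$.

For a set or multiset $F$ of edges, $V(F)$ is the set of their endpoints and $d_F(v)$ is the degree of $v$. The \emph{$F$-distance} is the distance in $(V,F)$. A \emph{2-matching} is a set $M$ of edges with $d_M(v)\leq 2$ for all $v$. The components of $(V,M)$ are the \emph{cycles} and the \emph{paths} of $M$, where an isolated node counts as a path. There are exactly $n-|M|$ paths. A node $v$ with $d_M(v)\leq 1$ is an \emph{end}. A \emph{pentagon} is a cycle of length $5$.

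We use one result from the literature as a black box.

\begin{theorem}[M\"omke and Svensson \cite{MS16}; see also \cite{SV14}]\label{thr:MS}
Let $D$ be a 2-connected graph. Let $R\subseteq E(D)$, and let some of the edges of $R$ be grouped into disjoint \emph{couples}. Suppose that:
\begin{enumerate}\itemsep0pt
\item the two edges of each couple share a node of degree at least $3$ in $D$;
\item $D$ stays connected after deleting any subset of $R$ that contains at most one edge of each couple.
\end{enumerate}
Then a tour of $D$ with at most $\frac43|E(D)|-\frac23|R|$ edges can be computed in polynomial time.
\end{theorem}

\section{Overview of Our Approach}\label{sec:overview}

A cycle of length $m$ can be attached to the rest of a tour by a doubled edge, at total cost $m+2$. This is at most $4/3$ per node if $m\geq 6$. We will see that long paths also cost about $4/3$ per node. So we would like to have a large 2-matching with no cycle of length at most $5$. We cannot exclude all pentagons, and they cost exactly $7/5$ per node. However, we can exclude some of them.

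\begin{definition}
A cycle $Z$ of $G$ is \emph{forbidden} if it has length $3$ or $4$, or if it is a pentagon and $G-V(Z)$ is disconnected. A 2-matching is \emph{feasible} if it contains no forbidden cycle. A set $X\subseteq E$ is \emph{augmenting} for a feasible 2-matching $M$ if $M\triangle X$ is a feasible 2-matching larger than $M$.
\end{definition}

\begin{figure}[t]
\caption{The algorithm. Here $K=K(\eps)$ is the constant of Lemma~\ref{lem:local}.}\label{alg:main}
\begin{algorithmic}[1]
\State $\APX\gets\emptyset$
\While{some set $X$ of at most $K$ edges is augmenting for $\APX$}
\State $\APX\gets\APX\triangle X$
\EndWhile
\State Obtain a simple graph $H$ from $G$ by contracting each pentagon of $\APX$ to a node.
\State Let $\Gamma$ be the subgraph of $H$ induced by the contracted nodes.
\State Compute a maximal matching $\mu$ of $\Gamma$.
\State In each component of $\Gamma$ that has at least $4$ nodes, all of them matched, drop one edge of $\mu$.
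\State Apply Lemma~\ref{lem:tour} to $H$ and to the 2-matching formed by $\mu$ and by the edges of $\APX$ outside its pentagons. The pairs are the edges of $\mu$.
\State Expand the pentagons by Lemma~\ref{lem:expand} and \textbf{return} the resulting tour.
\end{algorithmic}
\end{figure}

Our algorithm is given in Figure~\ref{alg:main}. It starts with a local search over feasible 2-matchings. The first lemma (proof in Section~\ref{sec:local}) shows that a local optimum has few paths.

\begin{lemma}\label{lem:local}
Let $\eps>0$ and $K=6\cdot 109^{\lceil 684/\eps\rceil}$. Every feasible 2-matching with more than $k+\eps n$ paths has an augmenting set of at most $K$ edges.
\end{lemma}

Next we contract the pentagons of $\APX$. The resulting graph $H$ has at least $n/5>2$ nodes. An original node is not a cut node of $H$ because $G$ is 2-connected, and a contracted node is not a cut node because its pentagon is not forbidden. Hence \emph{$H$ is 2-connected}. This is the reason for our choice of forbidden cycles. The contraction is cheap to undo.

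\begin{lemma}\label{lem:expand}
If $\APX$ has $c$ pentagons, then any tour of $H$ can be extended in polynomial time to a tour of $G$ with at most $5c$ additional edges.
\end{lemma}
\begin{proof}
View the edges of the tour as edges of $G$. Consider a pentagon $Z$, and let $T$ be the set of its nodes of odd degree. Then $|T|$ is even. If $T=\emptyset$ we add $Z$. Otherwise $Z$ splits into two nonempty sets of edges $J$ and $Z\setminus J$, each having $T$ as its set of odd nodes, and we can assume $|J|\leq 2$. We add one copy of each edge of $Z\setminus J$ and, if $|J|=2$, two copies of one edge of $J$. In all cases we add at most $5$ edges, which connect $V(Z)$ and make all its degrees even.
\end{proof}

The next lemma (proof in Section~\ref{sec:tour}) turns a 2-matching into a tour.

\begin{lemma}\label{lem:tour}
Let $H$ be a 2-connected graph with $N$ nodes, and let $M$ be a 2-matching of $H$ with $q$ cycles, all of length at least $6$. Suppose that some of the two-node paths of $M$ are marked as \emph{pairs}. Give one token to each pair and to each one-node path, give two tokens to every other path, and let $\tau$ be the total number of tokens.

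Call a pair \emph{lonely} if, in the subgraph of $H$ induced by the nodes of the paths of $M$, its component consists of pairs only. Let $t$ be the number of lonely pairs and $\lambda=\min\{t,\frac{t+q}{2}\}$. Then one can compute in polynomial time a tour of $H$ with at most
\[
\tfrac43N+\tfrac23(\tau+\lambda)-2
\]
edges.
\end{lemma}

Apart from the correction $\lambda$, a pentagon thus costs $5+\frac43+\frac23=7$ if it is unmatched in $\mu$, and only $5+\frac43+\frac13=5\cdot\frac43$ if it is matched. If few pentagons are matched, then $\OPT$ must visit many other nodes in order to move between pentagons, so the pentagons cannot cover almost all of $G$. The last lemma (proof in Section~\ref{sec:count}) quantifies this.

\begin{lemma}\label{lem:count}
Let $c$ be the number of pentagons of $\APX$, and let $\mu$ and $\lambda$ be as in line 8 of Figure~\ref{alg:main}. Then
\[
c-2|\mu|+2\lambda\leq\tfrac{7}{41}n+\tfrac{6}{41}(k+1).
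\]
\end{lemma}

These lemmas imply our main result.

\begin{proof}[Proof of Theorem~\ref{thr:main}]
The while loop has at most $n$ iterations, each taking time $n^{O(K)}$, and the remaining lines take polynomial time.

Let $p$ be the number of paths of the final $\APX$. By Lemma~\ref{lem:local}, $p\leq k+\eps n$. The graph $H$ is 2-connected and has $n-4c$ nodes. All cycles of the 2-matching in line 8 have length at least $6$. Its paths are the $p$ paths of $\APX$, the $|\mu|$ pairs, and $c-2|\mu|$ single nodes. Therefore $\tau\leq 2p+c-|\mu|$. By Lemmas~\ref{lem:expand}, \ref{lem:tour} and~\ref{lem:count}, the size of the returned tour is at most
\begin{align*}
&5c+\tfrac43(n-4c)+\tfrac23(2p+c-|\mu|+\lambda)-2\\
&\qquad=\tfrac43n+\tfrac43p+\tfrac13(c-2|\mu|+2\lambda)-2\\
&\qquad\leq\left(\tfrac43+\tfrac7{123}\right)n+\left(\tfrac43+\tfrac6{123}\right)k+\tfrac43\eps n
\;\leq\;\left(\tfrac{57}{41}+\tfrac43\eps\right)(n+k).
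\end{align*}
The claim follows by rescaling $\eps$.
\end{proof}

\paragraph{Comparison with \cite{BGJ23,NT26} and \cite{MS16,SV14}.}
From \cite{BGJ23} we take the idea that local search can handle excluded short cycles, because a poor solution can be moved towards the optimum in many places at once. We implement it with the scheme of \cite{NT26}, which performs many small exchanges in parallel and then traces an augmentation back to the original solution. Claim~\ref{clm:move} and Lemma~\ref{lem:back} below are adapted from that paper. The new points are that some pentagons can be excluded as well, and that the reference solution is a tour, which may contain forbidden cycles and nodes of large degree.

Bounding the size of a tour by the number of pendant ears, through Theorem~\ref{thr:MS}, is an idea of \cite{SV14}. We construct the ears from a 2-matching, so that the pendant ones are paid for by its paths and its cycles cause no loss.

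\section{Proof of Lemma~\ref{lem:local}}\label{sec:local}

Let $x(v):=d_{\OPT}(v)-2$. This is a nonnegative even number, and $\sum_v x(v)=2k$. We say that $v$ is \emph{repeated} if $x(v)\geq 2$.

Let $M$ be a feasible 2-matching. An edge of $M$ is \emph{good} if it appears in $\OPT$, and \emph{bad} otherwise. A node is \emph{saturated} if it is incident to two good edges.

\begin{definition}
A \emph{step} for $M$ is a set $X$ of at most $6$ edges such that either $X$ is augmenting, or $M\triangle X$ is a feasible 2-matching of size $|M|$ with more good edges than $M$. Two steps $X$ and $X'$ are \emph{independent} if the $M$-distance between $V(X)$ and $V(X')$ is at least $5$.
\end{definition}

We first show that a 2-matching with many paths has many independent steps.

\begin{lemma}[Many Steps]\label{lem:steps}
Every feasible 2-matching $M$ has a family of at least $(n-|M|-k)/684$ pairwise independent steps.
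\end{lemma}
\begin{proof}
We start with two kinds of steps. The two claims below hold for every feasible 2-matching.

Let $u$ be an end, and let $uv\notin M$ be an edge of $\OPT$ such that $v$ is not saturated. We say that $uv$ is \emph{blocked} if $M\cup\{uv\}$ contains a forbidden cycle $Z$ and the edge of $Z\cap M$ at $v$ is good. In this case $Z$ consists of $uv$ and an initial segment of the path of $M$ that starts at $u$. Since $v$ is not saturated, the edge of $M\setminus Z$ at $v$, if there is one, is bad.

\begin{Claim}\label{clm:move}
If $uv$ is as above and is not blocked, then there is a step consisting of $uv$ and at most one edge of $M$ at $v$.
\end{Claim}
\begin{proof}
Suppose that $M\cup\{uv\}$ contains no forbidden cycle. Then we add $uv$ and, if $d_M(v)=2$, we remove a bad edge at $v$. Otherwise, let $Z$ be the forbidden cycle. The edge of $Z\cap M$ at $v$ is bad, and we replace it by $uv$. This turns the path of $u$ into another path on the same nodes.
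\end{proof}

\begin{Claim}\label{clm:absorb}
Let $uv$ be blocked with cycle $Z$, and let $y\in V(Z)$. Let $w$ be an end of a path of $M$ that does not contain $u$, and suppose that $wy$ is an edge of $\OPT$. Then there is a step with at most $4$ edges whose nodes, other than $w$, are within $M$-distance $5$ of $y$.
\end{Claim}
\begin{proof}
Remove the edge of $M\setminus Z$ at $v$, if there is one, and add $uv$. Now $Z$ is a component. Remove one edge of $Z$ at $y$ and add $wy$. The result is a 2-matching without new cycles. We added two edges of $\OPT$, and we removed at most two edges, of which at most one is good.
\end{proof}

Let $\calX$ be a maximal family of pairwise independent steps for $M$. Let $U$ be the set of nodes within $M$-distance $9$ of $\bigcup_{X\in\calX}V(X)$. Then $|U|\leq 19\cdot12\cdot|\calX|=228|\calX|$. By the maximality of $\calX$:
\begin{equation}\tag{$*$}\label{eq:max}
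\text{no step for $M$ has all its nodes within $M$-distance $5$ of $V\setminus U$.}
\end{equation}
A node is \emph{closed} if it is saturated or belongs to $U$, and \emph{open} otherwise. Delete from $\OPT$ one copy of each good edge, and call the remaining copies \emph{free}. An end $u$ is incident to at least $2-d_M(u)$ free copies. A saturated node $y$ is incident to exactly $x(y)$ of them.

Each end $u\notin U$ will place $2-d_M(u)$ charges on nodes. An \emph{edge charge} is placed on a closed node along a free copy incident to that node. A \emph{local charge} is placed on a repeated node of the path of $u$. We use the first of the following cases that applies.

\case{(1) $u$ is isolated in $M$.}
No edge at $u$ is blocked. By Claim~\ref{clm:move} and \eqref{eq:max}, all the free copies at $u$ lead to closed nodes. We place edge charges along two of them.

\case{(2) Some free copy at $u$ leads to a closed node.}
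We place an edge charge along it.

\case{(3) All the edges of $\OPT$ at $u$ are copies of the edge $uw\in M$.}
Then $w$ is open, as Case (2) does not apply. Since $\OPT$ is connected and $n>2$, we have $d_{\OPT}(w)\geq 3$, so $w$ is repeated. We place a local charge on $w$.

\case{(4) None of the above.}
Some edge of $\OPT$ at $u$ is not in $M$. All such edges lead to open nodes, so by Claim~\ref{clm:move} and \eqref{eq:max} they are all blocked. Let $uv$ be one whose cycle $Z$ is longest. Then every edge of $\OPT$ at $u$ has both endpoints in $V(Z)$.

\case{(4.1) $Z$ contains a repeated node.}
We place a local charge on one such node.

\case{(4.2) All the nodes of $Z$ have degree $2$ in $\OPT$.}
Let $u'v$ be the edge of $Z\cap M$ at $v$. We call $u'$ the \emph{twin} of $u$. The two edges of $\OPT$ at $v$ are $uv$ and $u'v$. Let $ua$ and $u'b$ be the second edges of $\OPT$ at $u$ and at $u'$. We know that $a\in V(Z)$.

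\begin{Claim}\label{clm:twin}
$|Z|\geq 4$ and $b\notin V(Z)$.
\end{Claim}
\begin{proof}
We have $a\neq u'$, and equivalently $b\neq u$, since otherwise the triangle on $u,v,u'$ would be a component of $\OPT$. Thus $a,u,v,u'$ are distinct and $|Z|\geq 4$. Similarly $b\neq a$, since otherwise $\OPT$ would have a component with four nodes.

Assume by contradiction that $b\in V(Z)$. Then $Z$ is a pentagon with nodes $a,u,v,u',b$. An Euler tour of $\OPT$ visits these five nodes consecutively and never visits them again. The rest of the Euler tour is a walk through all the nodes of $G-V(Z)$. So $G-V(Z)$ is connected, and $Z$ is not forbidden.
\end{proof}

Both edges of $M$ at $u'$ are in $Z$, hence $u'b$ is a free copy. Let $M':=M\triangle\{uv,u'v\}$ be the \emph{rotation} of $M$ at $u$. It is feasible, it has the same size and the same number of good edges as $M$, and it has $u'$ as an end. So a step for $M'$ with at most $4$ edges, combined with the rotation, is a step for $M$.

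\begin{Claim}
The node $b$ is closed.
\end{Claim}
\begin{proof}
Assume that $b$ is open. Then $b$ is not saturated in $M'$ either. The path of $M'$ from $u'$ first visits all the nodes of $Z$, the last one being $v$. Suppose that $u'b$ is blocked in $M'$. Its cycle has length at most $5$ and $|Z|\geq 4$, so $b$ is the next node after $v$, and $vb$ is good. But $vb$ is the edge of $M\setminus Z$ at $v$, which is bad. Hence $u'b$ is not blocked, and Claim~\ref{clm:move} gives a step for $M'$. Combined with the rotation, this is a step for $M$ whose nodes are within $M$-distance $4$ of $u$ or of $b$. This contradicts \eqref{eq:max}.
\end{proof}

In Case (4.2) we place an edge charge on $b$ along $u'b$.

\medskip
The edge charges on a given node use distinct free copies. Indeed, a twin is not an end of $M$. Moreover, if two ends had the same twin $u'$, then both edges of $M$ at $u'$ would be good, whereas one of the two edges of $\OPT$ at $u'$ is not in $M$. Observe also that the ends of one path place at most $2$ charges in total. We can now bound the number of charges on a node $y$.
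\begin{itemize}\itemsep0pt
\item If $y\in U$, it receives at most $d_{\OPT}(y)$ edge charges and at most $2$ local charges. The total is at most $x(y)+4$.
\item If $y$ is open, it receives only local charges. If it receives any, then it is repeated, and their number is at most $2\leq x(y)$.
\item If $y\notin U$ is saturated and receives no local charge, it receives at most $x(y)$ charges.
\item Finally, let $y\notin U$ be saturated and receive a local charge. This charge comes from Case (4.1), so $y$ is repeated and lies on the cycle of a blocked edge. Suppose that an end $w\notin U$ of another path places an edge charge on $y$. We apply Claim~\ref{clm:absorb}, after the rotation at $w$ if the charge comes from Case (4.2). This gives a step for $M$ whose nodes are within $M$-distance $5$ of $y$ or of $w$, contradicting \eqref{eq:max}. So $y$ is charged only by the ends of its own path, hence at most $2\leq x(y)$ times.
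\end{itemize}
There are therefore at most $2k+4|U|$ charges, and
\[
2(n-|M|)=\sum_{v\in V}(2-d_M(v))\leq 2|U|+2k+4|U|\leq 2k+6\cdot228|\calX|.
\]
The lemma follows.
\end{proof}

The second ingredient lets us trace an augmenting set back through a round of independent steps.

\begin{lemma}[Tracing Back]\label{lem:back}
Let $X_1,\ldots,X_r$ be pairwise independent steps for $M$, none of them augmenting, and let $M':=M\triangle(X_1\cup\dots\cup X_r)$. Then $M'$ is feasible. If $D$ is augmenting for $M'$, then $M$ has an augmenting set of at most $109|D|$ edges.
\end{lemma}
\begin{proof}
For $I\subseteq\{1,\ldots,r\}$ let $M_I:=M\triangle\bigcup_{i\in I}X_i$. The sets $V(X_i)$ are disjoint, so $M_I$ is a 2-matching of size $|M|$. Assume that it contains a forbidden cycle $Z$. If $Z$ met two of the sets $V(X_i)$, $i\in I$, then a shortest subpath of $Z$ between two such sets would be a path in $M$ with at most $4$ edges, contradicting independence. So $Z$ is contained in $M$ or in some $M\triangle X_i$, which is impossible. Hence every $M_I$ is feasible, and in particular so is $M'$.

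Let $W$ be the set of nodes within $(M'\triangle D)$-distance $4$ of $V(D)$, and let $I:=\{i:V(X_i)\cap W\neq\emptyset\}$. Then $|I|\leq|W|\leq 18|D|$. Consider $M^*:=M_I\triangle D$. At the nodes of $W$ it has the same edges as $M'\triangle D$, and at all other nodes it has the same edges as $M_I$. Thus $M^*$ is a 2-matching. Since $M_I$ and $M'$ agree on $D$, we have $|M^*|-|M_I|=|M'\triangle D|-|M'|>0$.

A forbidden cycle of $M^*$ must contain an edge of $D$, since $M_I$ is feasible. Following the cycle from that edge we never leave $W$, so the cycle is contained in $M'\triangle D$, a contradiction. Hence $M\triangle M^*$ is augmenting for $M$, and it has at most $|D|+6|I|\leq 109|D|$ edges.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $M_0$ be feasible with $n-|M_0|>k+\eps n$. Given a feasible $M_i$ of size $|M_0|$, Lemma~\ref{lem:steps} provides more than $\eps n/684$ pairwise independent steps. If one of them is augmenting we stop. Otherwise we apply all of them and obtain a feasible $M_{i+1}$ of the same size, with more than $\eps n/684$ additional good edges.

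A 2-matching has at most $n$ edges, so we stop at some $i\leq 684/\eps$. At that point $M_i$ has an augmenting set of at most $6$ edges. By $i$ applications of Lemma~\ref{lem:back}, $M_0$ has one of at most $6\cdot109^i\leq K$ edges.
\end{proof}

\section{Proof of Lemma~\ref{lem:tour}}\label{sec:tour}

Contract each cycle of $M$ to a \emph{cycle node}, deleting loops and keeping parallel edges. Let $\hat H$ be the resulting multigraph. Its other nodes are called \emph{path nodes}. Since $H$ is 2-connected, $\hat H$ has no bridge and no path node is a cut node of $\hat H$. Consequently, each component of the subgraph induced by the path nodes lies in a unique block of $\hat H$. A block is \emph{active} if it contains a path node.

An \emph{ear} for a set $S$ of nodes is a path with at least one inner node whose two endpoints, and no other nodes, are in $S$. The endpoints must be distinct, except that for $|S|=1$ an ear is a cycle of length at least $3$ through $S$.

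\begin{lemma}[Ears]\label{lem:ears}
For each active block $B$ we can compute a subgraph $L_B$ of $B$ that contains all the path nodes of $B$ and is built from a single path node by adding ears, together with one inner path node of each ear, called its \emph{pivot}, such that the following holds. Call an ear \emph{pendant} if its pivot has degree $2$ in $L_B$, and let $\tau(B)$ be the number of tokens of the paths in $B$. Then there are at most $\tau(B)$ pendant ears, and at most $\tau(B)-1$ unless all the paths in $B$ are pairs.
\end{lemma}
\begin{proof}
Choose a path $P_0$ of $M$ in $B$, which is not a pair if possible, and let $r$ be an end of $P_0$. We start from $S=\{r\}$ and add ears until $S$ contains all the path nodes of $B$. If $r$ is the only path node, there is nothing to do. Otherwise $B$ is 2-connected, because it has no bridge and two path nodes are never joined by parallel edges.

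A path of $M$ in $B$ is \emph{untouched} if it is disjoint from $S$. We maintain the following.

\begin{invariant}\label{inv:tails}
Every path $P$ of $M$ in $B$ is untouched or meets $S$ in a set of consecutive nodes of $P$.
\end{invariant}

In the second case $P-S$ has at most two components, which we call \emph{tails}. The \emph{anchor} of a tail is the node of $S$ that precedes it on $P$.

Any path $R$ in $B-S$ can be \emph{straightened} as follows. Walk along $R$, and whenever an untouched path $P$ is reached, follow $P$ to the last node of $R$ that lies on $P$, and continue along $R$ from there. The result is a path with the same endpoints. It meets each untouched path in a subpath or not at all, its new nodes belong to untouched paths, and it still meets some untouched path if $R$ did.

We construct the next ear according to three cases.

\case{(1) There is a tail and $|S|\geq 2$.}
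Let $w$ be an anchor. Let $A$ be the union of the tails with anchor $w$, and let $A'$ be the union of $S\setminus\{w\}$ and all other tails. Since $B-w$ is connected, it contains a shortest path from $A$ to $A'$. The inner nodes of this path avoid $S$ and all the tails. We straighten its interior. Then we extend it from its first node along the corresponding tail to $w$. If its last node lies on a tail, we also extend it along that tail to the anchor, which is different from $w$.

\case{(2) There is a tail and $S=\{r\}$.}
The only tail is $P_0-r$. Let $e$ be the edge of $P_0$ at $r$. We take a shortest path in $B-e$ from the tail to $r$, straighten its interior, and close it to a cycle along $P_0$.

\case{(3) There is no tail.}
Let $u$ be a node of an untouched path. Since $B$ is 2-connected, there is an ear through $u$. We straighten its interior.

\medskip
In each case we obtain an ear $Q$ with an inner path node. If $Q$ meets a tail, then it contains an initial segment of that tail and no other node of it, and it has an endpoint at the anchor. So Invariant~\ref{inv:tails} is preserved.

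Suppose that, after adding $Q$, some inner node of $Q$ is the anchor of a tail. We choose this node as the pivot. The tail is eventually covered, and the first ear that meets it has an endpoint at the pivot. Hence $Q$ is not pendant.

Otherwise we choose any inner path node as the pivot, and we charge $Q$ to the path $P$ of $M$ that contains it. As no inner node of $Q$ is an anchor, either $P$ was untouched and is now entirely covered, or $Q$ has covered an entire tail of $P$. In the first situation this is the only charge to $P$. In the second, $P$ is charged at most once for each tail it had when it first met $S$, since afterwards its tails only shrink.

Thus every path is charged at most twice, and a path with at most two nodes is charged at most once. Moreover, $P_0$ is charged at most once, and not at all if it is a single node. So no path has more charges than tokens, and $P_0$ has fewer unless it is a pair.
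\end{proof}

Each $L_B$ is a single node or is 2-connected. Let $L$ be the spanning subgraph of $H$ formed by the cycles of $M$ and the edges of all the graphs $L_B$. We find a tour in each component of $L$ separately.

\begin{lemma}\label{lem:component}
Let $\Lambda$ be a component of $L$ with $N_\Lambda$ nodes and $\pi_\Lambda$ pendant ears. Then a tour of $\Lambda$ with at most $\frac43(N_\Lambda-1)+\frac23\pi_\Lambda$ edges can be computed in polynomial time.
\end{lemma}
\begin{proof}
The claim is trivial if $N_\Lambda=1$. Suppose that $\Lambda$ contains $h$ ears and $q_\Lambda$ cycles of $M$. The graphs $L_B$ lie in distinct blocks of $\hat H$, so after contracting the cycles of $M$ the cyclomatic number of $\Lambda$ is $h$. Therefore
\[
|E(\Lambda)|=N_\Lambda-1+h+q_\Lambda .
\]
Every cycle of a graph $L_B$ extends to a cycle of $L$, by inserting an arc of a cycle of $M$ at each of its cycle nodes. It follows that every block of $\Lambda$ is 2-connected, and that all the edges of one $L_B$ lie in the same block of $\Lambda$.

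We define a set $R$ of edges as follows.
\begin{itemize}\itemsep0pt
\item For each ear that is not pendant, we put in $R$ its two edges at the pivot, as a couple. The pivot has degree at least $3$ in the block of $\Lambda$ containing these edges.
\item For each pendant ear, we put in $R$ one of its edges, which belongs to no couple.
\item Let $C$ be a cycle of $M$ that is not itself a block of $\Lambda$. Some node of $C$ has degree at least $3$ in the block containing $C$. We put in $R$ the two edges of $C$ at this node, as a couple.
\end{itemize}
Delete a subset of $R$ with at most one edge of each couple. Each cycle of $M$ loses at most one edge, so it stays connected. Each ear loses at most one edge, so its inner nodes stay connected to the nodes added before it. Hence $\Lambda$ stays connected, and so does each of its blocks.

We apply Theorem~\ref{thr:MS} to each block that is not a cycle of $M$. A block that is a cycle $C$ of $M$ is its own tour, and $|C|\leq\frac43|C|-\frac43$. So in both cases each cycle of $M$ saves $\frac43$. The union of these tours is a tour of $\Lambda$ of size at most
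\[
\tfrac43|E(\Lambda)|-\tfrac43q_\Lambda-\tfrac43(h-\pi_\Lambda)-\tfrac23\pi_\Lambda
=\tfrac43(N_\Lambda-1)+\tfrac23\pi_\Lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tour}]
We join the tours of the components of $L$ by doubled edges of $H$. This costs $2$ per component, minus $2$ overall. We bound the cost of each component $\Lambda$ including this extra $2$. Let $\tau(\Lambda)$ be the number of tokens of the paths in $\Lambda$.

If $\Lambda$ contains no path node, it is a cycle of $M$, and it costs $N_\Lambda+2\leq\frac43N_\Lambda$. Otherwise, by Lemma~\ref{lem:component} it costs at most $\frac43N_\Lambda+\frac23(\pi_\Lambda+1)$. By Lemma~\ref{lem:ears} we have $\pi_\Lambda\leq\tau(\Lambda)$, and $\pi_\Lambda+1\leq\tau(\Lambda)$ unless all the paths in $\Lambda$ are pairs. In the latter case we call $\Lambda$ \emph{exceptional}. It remains to show that at most $\lambda$ components are exceptional.

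A component of $L$ that contains a path node of a block $B$ contains all the path nodes of $B$. Hence all the pairs in an exceptional component are lonely. If such a component has only one pair, then it also contains a cycle of $M$, because the corresponding $L_B$ is 2-connected and so has a third node. Suppose that $s_1$ exceptional components have one pair and $s_2$ have more. Then $s_1\leq q$ and $s_1+2s_2\leq t$. Therefore $s_1+s_2\leq\min\{t,\frac{t+q}2\}=\lambda$.
\end{proof}

\section{Proof of Lemma~\ref{lem:count}}\label{sec:count}

We identify the pentagons of $\APX$ with the nodes of $\Gamma$. Follow an Euler tour of $\OPT$ from an arbitrary node, and list its $n+k$ node visits in order. A \emph{run} is a maximal interval of the list consisting of visits to nodes of pentagons. All the pentagons visited by one run are in the same component of $\Gamma$.

For a component $Q$ of $\Gamma$, let $c_Q$ be the number of its pentagons, $\nu_Q$ the number of its edges in $\mu$, and $\sigma_Q\geq1$ the number of its runs. Let $5c_Q+k_Q$ be the number of visits to the nodes of its pentagons, so that $k_Q\geq0$. Define
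\[
\delta_Q:=c_Q-\sigma_Q-k_Q .
\]

\begin{Claim}\label{clm:gain}
For every component $Q$ of $\Gamma$ one has $2\nu_Q\geq\delta_Q/6$.
\end{Claim}
\begin{proof}
If an edge of $Q$ was dropped in line 7, then $c_Q\geq4$ and $2\nu_Q=c_Q-2\geq c_Q/6$.

Otherwise $\mu$ is a maximal matching in $Q$. Mark one visit to each of the $c_Q-2\nu_Q$ unmatched pentagons. No two of these pentagons are adjacent, so between two marked visits of the same run there is a visit to a matched pentagon. The matched pentagons receive at most $10\nu_Q+k_Q$ visits. Hence $c_Q-2\nu_Q\leq\sigma_Q+10\nu_Q+k_Q$, which is the claim.
\end{proof}

Let $t'$ be the number of components with $c_Q=2$. Each of them has $\nu_Q=1$ and $\delta_Q\leq1$. A lonely pair lies in a component of $\Gamma$ all of whose nodes are matched. After line 7 such a component has exactly two nodes, so $t\leq t'$. The definition of $\lambda$ then gives
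\[
2t'-2\lambda\geq\max\{0,\,t'-q\}\geq\tfrac6{41}(t'-q)\geq\tfrac6{41}\Big(\sum_{Q:\,c_Q=2}\delta_Q-q\Big).
\]
For every other component, Claim~\ref{clm:gain} gives $2\nu_Q\geq\max\{0,\delta_Q/6\}\geq\frac6{41}\delta_Q$. Summing up,
\begin{equation}\label{eq:gain}
2|\mu|-2\lambda\geq\tfrac6{41}\Big(\sum_Q\delta_Q-q\Big).
\end{equation}

Any two runs are separated by a visit outside the pentagons, and there are $n+k-5c-\sum_Qk_Q$ such visits. Thus $\sum_Q(\sigma_Q+k_Q)\leq n+k-5c+1$. The $q$ cycles have length at least $6$ and are disjoint from the pentagons, so $q\leq(n-5c)/6$. Therefore
\[
\sum_Q\delta_Q-q\geq c-\tfrac76(n-5c)-k-1=\tfrac{41}6c-\tfrac76n-(k+1).
\]
Together with \eqref{eq:gain}, this gives $2|\mu|-2\lambda\geq c-\frac7{41}n-\frac6{41}(k+1)$, as required.\qed

\end{document}
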